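\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Proposition}[Theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{Example}[Theorem]{Example}

\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\reg}{reg}
\DeclareMathOperator{\depth}{depth}
\newcommand{\mm}{\mathfrak m}

\begin{document}

\title{Powers of quadratic monomial ideals and linear quotients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $I$ be a monomial ideal generated in degree two. We show that all large
powers of $I$ have linear quotients if and only if the graph of $I$ is
gap-free. In that case $I^s$ has linear quotients as soon as $s$ is at least
the matching number of the graph. In particular these powers have a linear
resolution, as predicted by the conjecture of Nevo and Peeva.

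The same construction gives linear quotients for all $s\geq 2$ when every
anticycle of the gap-free graph is dominating. This applies, for instance, to
all gap-free graphs without an induced cricket.
\end{abstract}

\maketitle

\section*{Introduction}

Throughout, $S=K[x_1,\ldots,x_n]$ is a polynomial ring over a field, $\mm$ is
its graded maximal ideal, and $G(I)$ is the set of minimal monomial generators
of a monomial ideal $I$. Following Herzog and Takayama \cite{HT}, the ideal $I$
has \emph{linear quotients} if $G(I)$ can be listed as $u_1,\ldots,u_r$ so that
every colon ideal $(u_1,\ldots,u_{i-1}):u_i$ is generated by variables. Such a
list is an \emph{admissible order}. For an ideal generated in one degree this
combinatorial property implies a linear resolution over every field, and it is
strictly stronger than having one.

A basic problem is to understand how linear quotients behave under products.
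Soleyman Jahan and Zheng \cite{JZ} proved that they pass from $I$ to $\mm I$,
while in general they do not pass to products \cite{CH}. For powers, the case
that has received most attention is that of ideals generated in degree two.
These are the edge ideals $I(\Gamma)$ of graphs $\Gamma$, where loops are
allowed. Herzog, Hibi and Zheng \cite{HHZ} showed that if such an ideal has a
linear resolution, then so do all its powers. The powers even have linear
quotients, see \cite[Chapter~10]{HH} and \cite{BDMS}.

A power of $I(\Gamma)$ may have a linear resolution although $I(\Gamma)$ has
none. Francisco, H\`a and Van Tuyl observed that this can happen only if
$\Gamma$ is gap-free, that is, if any two edges of $\Gamma$ are joined by an
edge; see \cite{NP}. Nevo and Peeva \cite{NP} asked whether, conversely,
$I(\Gamma)^s$ has a linear resolution for every gap-free graph and all
$s\gg 0$. This statement has become known as the Nevo--Peeva conjecture. Nevo
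\cite{Ne} treated the square when $\Gamma$ is also claw-free. The conjecture was
proved for cricket-free graphs by Banerjee \cite{Ba}, for diamond-free graphs by
Erey \cite{Er}, and for locally linear graphs by Banerjee, Beyarslan and H\`a
\cite{BBH}. Minh and Vu \cite{MV} determined when the square and the cube have
a linear resolution.

Erey, Faridi, H\`a, Hibi, Kara and Macchia \cite{EFHHKM} proposed to attack the
conjecture through the stronger property of linear quotients. When $I(\Gamma)$
itself has no linear resolution, the admissible orders of powers that we know
of concern special families of graphs. They include the anticycles \cite{BDMS},
certain modified anticycles \cite{La}, and the families constructed in
\cite{EFHHKM}.

Our main result, Theorem~\ref{main}, gives admissible orders for all gap-free
graphs. It follows, in Theorem~\ref{equivalence}, that $\Gamma$ is gap-free if
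and only if $I(\Gamma)^s$ has linear quotients for every positive integer
$s\geq\nu(\Gamma)$, where $\nu(\Gamma)\leq n/2$ is the matching number. Thus the
Nevo--Peeva conjecture holds with linear quotients in place of linear
resolutions, with an explicit exponent, and for ideals that need not be
squarefree. Corollary~\ref{square} shows that the exponent $2$ suffices for the
gap-free graphs considered in \cite{Ba} and \cite{BBH}, and it contains the
theorem of \cite{BDMS} on anticycles.

We order the generators of $I^s$ in nested blocks. Each block consists of
multiples of a generator $c$ of a smaller power $I^k$, and it is subdivided
according to the edges of the graph of $I^{k+1}:c$. These graphs were introduced
by Banerjee \cite{Ba}, and we study them in Section~2. The colon ideals that
arise along the way are not generated by variables. We show in Section~3 that
their quadratic generators can always be kept equal to the squarefree edges of
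an induced subgraph, and that the subdivision can be steered so that no
anticycle is left at the last level. Dirac's theorem on chordal graphs then
removes all the quadrics in one step.

Section~4 works out the pentagon, for which the bound $\nu(\Gamma)$ is attained,
and lists two questions that we leave open.

\section{Background and preliminary lemmas}

In this section we introduce our conventions on graphs and a relative version
of linear quotients.

All graphs have their vertices in $X=\{x_1,\ldots,x_n\}$ unless stated
otherwise, and they may have loops. We identify edges with quadratic monomials.
Two variables $x,y$ are \emph{adjacent} if $xy$ is an edge, so $x$ is adjacent to
itself exactly when the loop $x^2$ is an edge. The edges of $\Gamma$ generate the
ideal $I(\Gamma)\subset S$. As in \cite{JZ} we write $I(\Gamma)^*$ for its
squarefree part, the ideal generated by the edges that are not loops. For
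$A\subset X$ the induced subgraph on $A$ is $\Gamma[A]$, and $(A)$ is the ideal
generated by $A$. The zero ideal counts as generated by variables. The
\emph{matching number} $\nu(\Gamma)$ is the largest number of pairwise coprime
squarefree edges.

The graph $\Gamma$ is \emph{gap-free} if for any two edges $xx'$ and $yy'$, loops
included, one of $x,x'$ is adjacent to one of $y,y'$. Two edges with a common
vertex always satisfy this condition. So for graphs without loops this is the
usual notion.

An \emph{anticycle} of $\Gamma$ is a set $C=\{z_1,\ldots,z_m\}$ of $m\geq5$
vertices, indexed modulo $m$, such that for $i\neq j$ the vertices $z_i,z_j$ are
adjacent if and only if $i-j\neq\pm1$. We shall use three simple facts.
\begin{enumerate}
\item[(A1)] $\nu(\Gamma[C])\geq 2$, because of the edges $z_1z_3$ and $z_2z_4$.
\item[(A2)] A subset of $C$ which spans no edge is contained in some
$\{z_i,z_{i+1}\}$.
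\item[(A3)] If $\Gamma$ is gap-free, then no $z_i^2$ is an edge, because $z_i$ is
adjacent to neither end of the edge $z_{i-1}z_{i+1}$.
\end{enumerate}
We call $C$ \emph{exposed} if some edge of $\Gamma$ has an end that is adjacent
to no vertex of $C$. If $\Gamma$ has no isolated vertices, this says that $C$ is
not a dominating set.

A graph without loops is \emph{chordal} if it has no induced cycle of length at
least $4$, and a vertex is \emph{simplicial} if its neighbors form a clique.
Dirac \cite{Di} proved that a chordal graph is complete or has two nonadjacent
simplicial vertices. We need the following standard consequence.

\begin{Lemma}\label{dirac}
Let $\Gamma$ be gap-free, $A\subset X$ and $y\in X\setminus A$. Suppose that
$\Gamma[A\cup\{y\}]$ has no anticycle and that $y$ has a neighbor in $A$. Then
$y$ has a neighbor $w\in A$ such that the vertices of $A\setminus\{w\}$ not
adjacent to $w$ span no squarefree edge.
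\end{Lemma}

\begin{proof}
Let $H$ be the graph on $A\cup\{y\}$ in which two distinct vertices are joined
if they are not adjacent in $\Gamma$. It has no induced $4$-cycle since $\Gamma$
is gap-free, and no longer induced cycle since there is no anticycle. So $H$ is
chordal.

Restrict $H$ to the $\Gamma$-neighbors of $y$ in $A$, and let $U$ be the vertex
set of a connected component. Let $U'$ consist of the vertices outside $U$ that
have an $H$-neighbor in $U$. Each vertex of $U'$ is joined to $y$ in $H$. The set
$U'$ is a clique of $H$. Indeed, if two of its vertices were not joined, then a
shortest path between them through $U$ would form, together with $y$, an induced
cycle of length at least $4$.

By Dirac's theorem $H[U\cup U']$ therefore has a simplicial vertex $w\in U$. All
$H$-neighbors of $w$ lie in $U\cup U'$, so they form a clique of $H$. This is the
assertion.
\end{proof}

Let $J$ and $L$ be monomial ideals. We say that $J$ has \emph{linear quotients
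over $L$ in degree $d$} if there are monomials $u_1,\ldots,u_r$ of degree $d$,
with $r\geq0$, such that $J+L=L+(u_1,\ldots,u_r)$ and each ideal
\[
(L,u_1,\ldots,u_{i-1}):u_i
\]
is generated by variables. In particular these colon ideals are proper, so
$u_i\notin L$ and hence $u_i\in J$. For $L=0$ the definition says that $J$ is
generated in degree $d$ and has linear quotients.

The next lemma assembles such orders from blocks, in the spirit of the ordering
of $G(\mm I)$ in \cite[Lemma~2.5]{JZ}.

\begin{Lemma}\label{glue}
Let $J$ and $L$ be monomial ideals, and let $e_1,\ldots,e_t$ be quadratic
monomials with $J\subset L+(e_1,\ldots,e_t)$. Suppose that for every $j$ the
ideal $J:e_j$ has linear quotients over
\[
L_j=(L,e_1,\ldots,e_{j-1}):e_j
\]
in degree $d-2$. Then $J$ has linear quotients over $L$ in degree $d$.
\end{Lemma}

\begin{proof}
Put $E_j=(L,e_1,\ldots,e_j)$ and $J_j=(J+L)\cap E_j$. Then $J_0=L$ and
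$J_t=J+L$. Fix $j$, and let $v_1,\ldots,v_r$ be the monomials given by the
hypothesis on $J:e_j$. Each $e_jv_i$ lies in $J$, hence in $J_j$.

A monomial of $J_j$ that is not in $J_{j-1}$ does not belong to $E_{j-1}$. So it
has the form $e_jv$ with $v\in J:e_j$ and $v\notin L_j$, and then $v$ is
divisible by some $v_i$. This gives
\[
J_j=J_{j-1}+(e_jv_1,\ldots,e_jv_r).
\]
Since $e_jv_i\in J$, we have $J_{j-1}:e_jv_i=E_{j-1}:e_jv_i=L_j:v_i$. Therefore
\[
(J_{j-1},e_jv_1,\ldots,e_jv_{i-1}):e_jv_i=(L_j,v_1,\ldots,v_{i-1}):v_i,
\]
and this ideal is generated by variables. It remains to concatenate the lists
$e_jv_1,\ldots,e_jv_r$ for $j=1,\ldots,t$.
\end{proof}

\section{Colon ideals of powers}

In this section $I=I(\Gamma)$. We attach a graph to each generator of a power of
$I$ and compare these graphs with one another.

The set $G(I^k)$ consists of all products of $k$ edges, and $G(I^0)=\{1\}$. For
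$c\in G(I^k)$ let $\Gamma_c$ be the graph on $X$ whose edges are the quadratic
monomials $e$ with $ce\in I^{k+1}$. For such an edge $ce\in G(I^{k+1})$. We have
$\Gamma_1=\Gamma$. If $e$ is an edge of $\Gamma$, then every edge of $\Gamma_c$ is
an edge of $\Gamma_{ce}$. In particular $\Gamma\subset\Gamma_c$ for all $c$.

For a monomial $u$ let $\Gamma^u$ be the graph without loops that has one vertex
for each occurrence of a variable in $u$. Two distinct vertices are joined if the
corresponding variables are adjacent in $\Gamma$. Thus $u\in I^k$ if and only if
$\Gamma^u$ has a matching with $k$ edges.

Given $c\in G(I^k)$, fix a perfect matching $M$ of $\Gamma^c$. For a monomial $b$
we regard $\Gamma^c$ as an induced subgraph of $\Gamma^{cb}$ and call the other
vertices \emph{new}. An \emph{augmenting path} is a path between two distinct new
vertices whose edges lie alternately outside and inside $M$. Its inner vertices
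belong to $\Gamma^c$, and with each of them it contains the incident edge of $M$.
By Berge's theorem \cite{Be}, $\Gamma^{cb}$ has a matching larger than $M$ if and
only if it has an augmenting path. Consequently, two distinct new vertices
corresponding to $x$ and $y$ are joined by an augmenting path if and only if $xy$
is an edge of $\Gamma_c$.

For graphs without loops, parts (a) and (d) of the next lemma are due to Banerjee
\cite{Ba}. Parts (b) and (c) are forms of the exchange property of matchable sets,
compare \cite{Bo}.

\begin{Lemma}\label{paths}
Let $c\in G(I^k)$, and let $x,x',y,y'$ be variables, not necessarily distinct.
\begin{enumerate}
\item[(a)] $I^{k+1}:c=I(\Gamma_c)$.
\item[(b)] If $cxx'yy'\in I^{k+2}$, then the list $x,x',y,y'$ can be split into
two pairs, each of which is an edge of $\Gamma_c$.
\item[(c)] If $xx'$ and $yy'$ are edges of $\Gamma_c$, and $x$ is adjacent in
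$\Gamma_c$ to neither $y$ nor $y'$, then $cxx'yy'\in I^{k+2}$.
\item[(d)] If $\Gamma$ is gap-free, then so is $\Gamma_c$.
\end{enumerate}
\end{Lemma}

\begin{proof}
(a) If $b$ is a monomial with $cb\in I^{k+1}$, then $\Gamma^{cb}$ has an
augmenting path. Its ends give an edge of $\Gamma_c$ dividing $b$. The other
inclusion holds by definition.

For the remaining parts we work in $\Gamma^{cxx'yy'}$, and we denote its four new
vertices also by $x,x',y,y'$.

(b) This graph has a perfect matching $M'$. The symmetric difference of $M$ and
$M'$ consists of cycles and of two disjoint augmenting paths, whose ends are the
four new vertices.

(c) Let $P$ be an augmenting path from $x$ to $x'$, and $Q$ one from $y$ to $y'$.
Suppose they meet, and let $v$ be the first vertex of $P$, starting from $x$, that
lies on $Q$. The partner of $v$ in $M$ also lies on $Q$, so $P$ enters $v$ by an
edge outside $M$. Follow $P$ up to $v$, and then follow $Q$ in the direction of
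the edge of $M$ at $v$. This is an augmenting path from $x$ to $y$ or $y'$,
contrary to the hypothesis. Hence $P$ and $Q$ are disjoint, and augmenting along
both gives a perfect matching.

(d) Let $xx'$ and $yy'$ be edges of $\Gamma_c$, with paths $P$ and $Q$ as above.
If the paths meet, we have just seen that $x$ is adjacent to $y$ or $y'$ in
$\Gamma_c$. If they are disjoint, apply the gap-free condition to an edge of $P$
and an edge of $Q$. It yields a vertex $p$ of $P$ joined to a vertex $q$ of $Q$.
As $P$ has odd length, $p$ is connected to one end of $P$ by a subpath of even
length, possibly zero. The same holds for $q$ and $Q$. These two subpaths and the
edge $pq$ form an augmenting path from one of $x,x'$ to one of $y,y'$.
\end{proof}

When $e$ is an edge of $\Gamma_c$ but not of $\Gamma$, the graph $\Gamma_{ce}$
need not contain $\Gamma_c$. Away from the neighbors of one end of $e$, however,
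nothing changes.

\begin{Corollary}\label{stable}
Let $yw$ be an edge of $\Gamma_c$, and let $A\subset X$ contain no vertex adjacent
to $w$ in $\Gamma_c$. Then $\Gamma_{cyw}[A]=\Gamma_c[A]$.
\end{Corollary}

\begin{proof}
Let $a,a'\in A$. If $aa'$ is an edge of $\Gamma_c$, then it is an edge of
$\Gamma_{cyw}$ by Lemma~\ref{paths}(c), applied to $wy$ and $aa'$. If $aa'$ is an
edge of $\Gamma_{cyw}$, then by Lemma~\ref{paths}(b) the list $y,w,a,a'$ splits
into two edges of $\Gamma_c$. Here $w$ must be paired with $y$, so $aa'$ is an edge
of $\Gamma_c$.
\end{proof}

Next we locate the anticycles of $\Gamma_c$. For graphs without loops it was shown
in \cite{Ba} that they are anticycles of $\Gamma$, and related arguments appear in
\cite{BBH}. We give a proof of the precise statement that we need.

\begin{Proposition}\label{anticycle}
Let $\Gamma$ be gap-free, $c\in G(I^k)$, and $C$ an anticycle of $\Gamma_c$. Then
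$C$ is an anticycle of $\Gamma$, and no vertex of $C$ divides $c$. If $k\geq1$,
then $C$ is exposed in $\Gamma$.
\end{Proposition}

\begin{proof}
Let $C=\{z_1,\ldots,z_m\}$, and write $c$ as a product of $k$ edges of $\Gamma$.
We first prove the following claim.

\smallskip
\emph{Let $pp'$ be one of the factors and $c_0=c/pp'$. If $p$ is adjacent in
$\Gamma$ to some $z\in C$, then $p'$ is adjacent in $\Gamma_{c_0}$ to no vertex of
$C$.}
\smallskip

We have $\Gamma\subset\Gamma_{c_0}\subset\Gamma_c$, and all three graphs are
gap-free. Let $Y$ and $Y'$ be the sets of vertices of $C$ adjacent in
$\Gamma_{c_0}$ to $p$ and to $p'$, respectively.

Every edge $z_iz_j$ of $\Gamma_c[C]$ has an end in $Y\cup Y'$. Indeed, by
Lemma~\ref{paths}(b) the list $p,p',z_i,z_j$ splits into two edges of
$\Gamma_{c_0}$. Either $z_i$ is paired with $p$ or $p'$, or $z_iz_j$ is an edge of
$\Gamma_{c_0}$ and we use that $\Gamma_{c_0}$ is gap-free. By (A2) it follows that
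$Y\cup Y'$ is all of $C$ or an interval in its cyclic order.

The vertex $z$ lies in $Y$. It does not lie in $Y'$, for otherwise
$cz^2=(c_0p'z)(pz)\in I^{k+1}$, which contradicts (A3) for $\Gamma_c$. Suppose
that $Y'\neq\emptyset$. Walking from $z$ through the interval $Y\cup Y'$, we find
$z_i\in Y\setminus Y'$ and $z_j\in Y'$ with $j=i\pm1$. Then $z_ip$ and $z_jp'$ are
edges of $\Gamma_{c_0}$, and in this graph $z_i$ is adjacent to neither $z_j$ nor
$p'$. Lemma~\ref{paths}(c) gives $cz_iz_j\in I^{k+1}$. This is impossible, since
consecutive vertices of $C$ are not adjacent in $\Gamma_c$. So $Y'=\emptyset$, as
claimed.

We now show $\Gamma_c[C]=\Gamma[C]$ by induction on $k$. If no variable dividing
$c$ has a $\Gamma$-neighbor in $C$, then an augmenting path between new copies of
vertices of $C$ is a single edge, and we are done. Otherwise the claim applies to
some factor. Corollary~\ref{stable} then gives $\Gamma_c[C]=\Gamma_{c_0}[C]$, and
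the induction hypothesis applies to $c_0$.

Finally, the claim shows that each factor $pp'$ has an end with no
$\Gamma$-neighbor in $C$. Hence $C$ is exposed if $k\geq1$. Moreover, neither $p$
nor $p'$ lies in $C$, since otherwise both would have a $\Gamma$-neighbor in $C$.
\end{proof}

\section{Powers with linear quotients}

In this section we construct the admissible orders. Up to and including
Theorem~\ref{main}, the graph $\Gamma$ is gap-free and $I=I(\Gamma)$.

By a \emph{triple of level $k$} we mean $(c,A,B)$, where $c\in G(I^k)$ and $A,B$
are disjoint subsets of $X$. We associate with it the ideal
\[
L(c,A,B)=(B)+I(\Gamma_c[A])^*.
\]
Choose an order $y_1,\ldots,y_t$ of $X\setminus(A\cup B)$, and put
$A_i=A\cup\{y_1,\ldots,y_{i-1}\}$. For each $i$ choose also an order of the
$\Gamma_c$-neighbors of $y_i$ in $A_i$. These choices determine the following
list of edges of $\Gamma_c$:
\begin{enumerate}
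\item[(1)] first the edges $y_iw$ with $w\in A_i$, ordered by $i$ and, for fixed
$i$, by $w$;
\item[(2)] then the loops $y^2$ with $y\notin B$, in any order.
\end{enumerate}
We call it an \emph{edge list} of the triple. It consists of all edges of
$\Gamma_c$ that are not in $L(c,A,B)$. For $e$ in the list we set
\[
L_e=\bigl(L(c,A,B)+(e' : e' \text{ precedes } e)\bigr):e .
\]
The point of the construction is that $L_e$ again comes from a triple.

\begin{Lemma}\label{step}
For every $e$ in an edge list of $(c,A,B)$ we have $L_e=L(ce,A',B')$, where $A'$
and $B'$ are as follows. Adjacency refers to $\Gamma_c$.
\begin{enumerate}
\item[(a)] If $e=y_iw$ with $w\in A_i$, then $B'$ consists of $B$, the neighbors
of $y_i$ in $A_i$ that precede $w$, and the neighbors of $w$ in
$A_i\setminus\{w\}$. Further, $A'=A_i\setminus(B'\cup\{w\})$.
\item[(b)] If $e=y^2$, then $B'$ consists of $B$ and the neighbors of $y$ other
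than $y$. Further, $A'=X\setminus(B'\cup\{y\})$, and $A'$ spans no edge of
$\Gamma_c$.
\end{enumerate}
In both cases $\Gamma_{ce}[A']=\Gamma_c[A']$.
\end{Lemma}

\begin{proof}
The set $A'$ contains no neighbor of $w$ in case (a), and no neighbor of $y$ in
case (b). So the last assertion follows from Corollary~\ref{stable}, and it
suffices to show that $L_e=(B')+I(\Gamma_c[A'])^*$.

(a) The ideal generated by $L(c,A,B)$ and the edges preceding $e$ is
\[
(B)+I(\Gamma_c[A_i])^*+(y_iw' : w'\text{ precedes }w).
\]
Note that $y_i\notin A_i$ and $y_i,w\notin B$. Taking the colon with $y_iw$
replaces each generator $y_iw'$ by $w'$ and each generator $aw$ of
$I(\Gamma_c[A_i])^*$ by $a$. The other generators do not change. The result is
$(B')+I(\Gamma_c[A'])^*$.

(b) Now the corresponding ideal is generated by $B$, all squarefree edges of
$\Gamma_c$, and some loops different from $y^2$. Taking the colon with $y^2$
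replaces each edge $ay$ by $a$ and leaves the other generators unchanged. Since
$\Gamma_c$ is gap-free and $y^2$ is an edge, every edge not divisible by $y$ has
an end in $B'$. Hence $L_e=(B')$, and $A'$ spans no edge.
\end{proof}

In the absence of anticycles one step of the construction is enough.

\begin{Proposition}\label{last}
Let $(c,A,B)$ be a triple such that $\Gamma_c[X\setminus B]$ has no anticycle.
Then $I(\Gamma_c)$ has linear quotients over $L(c,A,B)$ in degree $2$.
\end{Proposition}

\begin{proof}
Order $X\setminus(A\cup B)$ arbitrarily. For each $i$ we order the
$\Gamma_c$-neighbors $w_1,w_2,\ldots$ of $y_i$ in $A_i$ recursively. We let $w_j$
be the vertex given by Lemma~\ref{dirac} for the graph $\Gamma_c$, the vertex
$y_i$ and the set $A_i\setminus\{w_1,\ldots,w_{j-1}\}$. For the resulting edge
list, none of the sets $A'$ in Lemma~\ref{step} spans a squarefree edge of
$\Gamma_c$. So $L_e=(B')$ for every $e$ in the list.
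\end{proof}

We come to the main theorem.

\begin{Theorem}\label{main}
Let $\Gamma$ be a gap-free graph, possibly with loops, and let $W\subset X$
contain every exposed anticycle of $\Gamma$. Then $I(\Gamma)^s$ has linear
quotients for all
\[
s\geq\max\{2,\ \nu(\Gamma[W])\}.
\]
\end{Theorem}

\begin{proof}
Put $\nu=\nu(\Gamma[W])$. For a triple $(c,A,B)$ of level $k$ let
\[
T=W\setminus(B\cup\supp c),
\]
where $\supp c$ is the set of variables dividing $c$. We call the triple
\emph{good} if it satisfies the following two conditions.
\begin{enumerate}
\item[(G1)] $\nu(\Gamma[T])\leq\max\{\nu-k,0\}$.
\item[(G2)] Either $T\subset A$, or else $A\subset T$ and $c$ is squarefree with
$\supp c\subset W$.
\end{enumerate}
We prove the following statement by descending induction on $k$.

\smallskip
\emph{If $(c,A,B)$ is a good triple of level $k\leq s-1$, then $I^s:c$ has linear
quotients over $L(c,A,B)$ in degree $2(s-k)$.}
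\smallskip

The triple $(1,\emptyset,\emptyset)$ is good and its ideal is zero, so this
statement contains the theorem.

Let $k=s-1$. Then $k\geq1$, and (G1) gives $\nu(\Gamma[T])\leq1$. By
Proposition~\ref{anticycle}, an anticycle of $\Gamma_c[X\setminus B]$ would be an
exposed anticycle of $\Gamma$ disjoint from $\supp c$. It would therefore lie in
$T$, which (A1) excludes. As $I^s:c=I(\Gamma_c)$, Proposition~\ref{last} gives
the assertion.

Now let $k<s-1$. Let $T^\circ$ be the set of ends of the squarefree edges of
$\Gamma[T]$. We choose an edge list of $(c,A,B)$ according to two rules.
\begin{itemize}
\item In the order $y_1,\ldots,y_t$, the elements of $T\setminus A$ come first.
\item Among the neighbors of $y_i$ in $A_i$, those in $T^\circ$ come first.
\end{itemize}
By Lemma~\ref{paths}(a) we have $I^s:c\subset I^{k+1}:c=I(\Gamma_c)$. So $I^s:c$
is contained in the ideal generated by $L(c,A,B)$ and the list. Also
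$(I^s:c):e=I^s:ce$. In view of Lemma~\ref{glue} and the induction hypothesis, it
is enough to show that each triple $(ce,A',B')$ of Lemma~\ref{step} is good. Its
level is $k+1$, and the set that replaces $T$ is
\[
T'=T\setminus(B'\cup\supp e).
\]
There are three cases.

\smallskip
\emph{Case 1: $e=y_iw$ with $w\in A_i$ and $y_i\in T$.} Since $y_i\notin A$, the
second alternative of (G2) holds. By the first rule $A_i\subset T$. Hence $y_i$
and $w$ are distinct elements of $T$, and $ce$ is squarefree with support in $W$.
Moreover $A'\subset T'$, so (G2) holds for the new triple.

The squarefree monomial $ce$ lies in $G(I^{k+1})$. It is thus a product of $k+1$
pairwise coprime squarefree edges of $\Gamma[W]$, and none of them meets $T'$.
It follows that $\nu(\Gamma[T'])\leq\nu-k-1$, which gives (G1).

\smallskip
\emph{Case 2: $e=y_iw$ with $w\in A_i$ and $y_i\notin T$.} By the first rule
$T\subset A_i$. So $T'\subset A'$, and (G2) holds.

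Suppose $w\in T^\circ$, and let $aw$ be a squarefree edge of $\Gamma[T]$. It is
also an edge of $\Gamma_c$, so $a\in B'$. Thus $aw$ does not meet $T'$, and
$\nu(\Gamma[T'])\leq\nu(\Gamma[T])-1$. This gives (G1).

Suppose $w\notin T^\circ$. By the second rule $B'$ contains all vertices of
$T^\circ$ adjacent to $y_i$ in $\Gamma_c$. It also contains all vertices of
$T^\circ$ adjacent to $w$ in $\Gamma_c$. Since $\Gamma_c$ is gap-free and contains
$\Gamma$, every squarefree edge of $\Gamma[T]$ has an end of one of these two
kinds. Hence $\nu(\Gamma[T'])=0$.

\smallskip
\emph{Case 3: $e=y^2$.} By Lemma~\ref{step}(b) we have $T'\subset A'$, and $A'$
spans no edge of $\Gamma_c$, hence none of $\Gamma$. Both conditions follow.
\end{proof}

Taking $W=X$ we obtain a characterization of the quadratic monomial ideals whose
large powers have linear quotients.

\begin{Theorem}\label{equivalence}
Let $I=I(\Gamma)$ be a nonzero monomial ideal generated in degree $2$. The
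following conditions are equivalent.
\begin{enumerate}
\item[(i)] $\Gamma$ is gap-free.
\item[(ii)] $I^s$ has linear quotients for every positive integer
$s\geq\nu(\Gamma)$.
\item[(iii)] $I^s$ has linear quotients for some $s\geq1$.
\item[(iv)] $I^s$ has a linear resolution for some $s\geq1$.
\end{enumerate}
\end{Theorem}

\begin{proof}
(i)$\Rightarrow$(ii): For $s\geq2$ this is Theorem~\ref{main} with $W=X$. If
$s=1$, then $\nu(\Gamma)\leq1$ and $\Gamma$ has no anticycle by (A1). So
Proposition~\ref{last} applies to $(1,\emptyset,\emptyset)$.

The implication (ii)$\Rightarrow$(iii) is trivial, and (iii)$\Rightarrow$(iv)
holds for any ideal generated in one degree \cite{HT}.

(iv)$\Rightarrow$(i): For graphs without loops this is the observation of
Francisco, H\`a and Van Tuyl. In general, suppose that the edges $e$ and $f$
violate the gap-free condition. Then their supports are disjoint and no edge joins
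them. The syzygy between $e^s$ and $f^s$ is a combination of linear syzygies.
Hence there is a sequence of generators of $I^s$ leading from $e^s$ to $f^s$, all
dividing $e^sf^s$, in which each term arises from the previous one by exchanging
one variable for another. Every term has even degree in the variables of
$\supp e$, and an exchange alters this degree by at most $1$. So this degree is
constant. But it equals $2s$ for $e^s$ and $0$ for $f^s$.
\end{proof}

In particular the conjecture of Nevo and Peeva holds.

\begin{Corollary}\label{nevopeeva}
Let $\Gamma$ be a gap-free simple graph on $n$ vertices with at least one edge.
Over any field, $I(\Gamma)^s$ has a linear resolution for all
$s\geq\nu(\Gamma)$, and so for all $s\geq\lfloor n/2\rfloor$.
\end{Corollary}

At the other extreme we may have $W=\emptyset$. A \emph{cricket} is a triangle
with two pendant edges attached at the same vertex.

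\begin{Corollary}\label{square}
Let $\Gamma$ be a gap-free simple graph without exposed anticycles. Then
$I(\Gamma)^s$ has linear quotients for all $s\geq2$. This holds in particular for
every gap-free simple graph without an induced cricket.
\end{Corollary}

\begin{proof}
The first assertion is Theorem~\ref{main} with $W=\emptyset$. For the second, let
$C$ be an exposed anticycle, and let $pp'$ be an edge such that $p'$ has no
neighbor in $C$. Then $p,p'\notin C$. As $\Gamma$ is gap-free, the vertices of $C$
not adjacent to $p$ span no edge. By (A2), $p$ is adjacent to three consecutive
vertices $z_1,z_2,z_3$ of $C$. Now $\{p,p',z_1,z_2,z_3\}$ induces a cricket with
triangle $\{p,z_1,z_3\}$.
\end{proof}

A cricket contains an induced claw, and hence three pairwise nonadjacent vertices.
So Corollary~\ref{square} covers the gap-free graphs that are claw-free, and the
complements of all graphs of girth at least $5$. The anticycles of \cite{BDMS} are
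a special case. It also covers the gap-free locally linear graphs of \cite{BBH},
since in such a graph the non-neighbors of a non-isolated vertex contain no
anticycle.

We record two further consequences, related to the topics of \cite{JZ}.

\begin{Corollary}
Let $\Gamma$ be gap-free, $I=I(\Gamma)\neq0$ and $s\geq\max\{1,\nu(\Gamma)\}$.
\begin{enumerate}
\item[(a)] $\mm^jI^s$ has linear quotients for all $j\geq0$.
\item[(b)] $I^s$ has a Stanley decomposition $I^s=\bigoplus_i u_iK[Z_i]$ with
$|Z_i|\geq\depth I^s$ for all $i$.
\end{enumerate}
\end{Corollary}

\begin{proof}
Part (a) follows because linear quotients pass from an ideal $J$ to $\mm J$
\cite[Lemma~2.5]{JZ}. For (b) take an admissible order $u_1,\ldots,u_r$ of
$G(I^s)$, and let $Z_i$ be the set of variables outside
$(u_1,\ldots,u_{i-1}):u_i$. Then $I^s=\bigoplus_iu_iK[Z_i]$. By the mapping cone
resolution of \cite{HT}, the projective dimension of $I^s$ is
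$\max_i(n-|Z_i|)$. Hence $\depth I^s=\min_i|Z_i|$.
\end{proof}

\section{Examples and open questions}

We first illustrate the construction in the smallest case in which the ideal
itself has no linear quotients.

\begin{Example}
Let $I=(x_1x_2,x_2x_3,x_3x_4,x_4x_5,x_1x_5)$ be the edge ideal of the pentagon.
This graph is an anticycle, so $I$ has no linear resolution by Fr\"oberg's theorem
\cite{Fr}. Its matching number is $2$. Thus the bound in
Theorem~\ref{equivalence} cannot be lowered to $\nu(\Gamma)-1$.

In the table below, the first column is an edge list of
$(1,\emptyset,\emptyset)$. The last column shows edge lists of the five resulting
triples, chosen as in Proposition~\ref{last}.
\[
\begin{array}{c|c|l}
e & L_e & \text{edges of $\Gamma_e$ not in $L_e$}\\ \hline
x_1x_2 & 0 & x_1x_2,\ x_2x_3,\ x_3x_4,\ x_3x_5,\ x_1x_5,\ x_4x_5\\
x_2x_3 & (x_1) & x_2x_3,\ x_3x_4,\ x_4x_5\\
x_3x_4 & (x_2) & x_3x_4,\ x_4x_5,\ x_1x_5\\
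x_1x_5 & (x_2,\ x_3x_4) & x_4x_5,\ x_1x_5\\
x_4x_5 & (x_1,\ x_3) & x_4x_5
\end{array}
\]
Multiplying the entries of each row by $e$ and reading row by row gives an
admissible order of the $15$ generators of $I^2$. The quadric $x_3x_4$ in the
fourth row reflects the failure of linear quotients for $I$. It disappears from
the colon ideals at the second level.
\end{Example}

\begin{Example}
No exponent works for all gap-free graphs. Nevo and Peeva \cite{NP} found a
gap-free graph for which $I^2$ has no linear resolution. More generally, there are
gap-free simple graphs whose edge ideals have arbitrarily large regularity, see
\cite{CKV}. For a monomial ideal $J$ one has $\reg\sqrt J\leq\reg J$ by \cite{Ra}.
So if $I$ is such an edge ideal and $I^s$ has linear quotients, then
$2s\geq\reg I$.
\end{Example}

We have not determined the first power with linear quotients. Dao, Huneke and
Schweig \cite{DHS} proved that the regularity of the edge ideal of a gap-free
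graph on $n$ vertices is $O(\log n)$. Can the matching number in
Theorem~\ref{equivalence} be replaced by a bound of this order, or by a function
of $\reg I$ alone?

It is conjectured in \cite{EFHHKM} that if $I(\Gamma)^q$ has linear quotients,
then so does $I(\Gamma)^s$ for every $s\geq q$; see also \cite{HS}. The
implication (iii)$\Rightarrow$(ii) of Theorem~\ref{equivalence} proves this for
all $s\geq\nu(\Gamma)$. The finitely many exponents with $q<s<\nu(\Gamma)$ are not
covered by our argument in general.

\begin{thebibliography}{99}

\bibitem{Ba} A.~Banerjee, The regularity of powers of edge ideals,
J. Algebraic Combin. {\bf 41} (2015), 303--321.

\bibitem{BBH} A.~Banerjee, S.~K.~Beyarslan and H.~T.~H\`a, Regularity of powers
of edge ideals: from local properties to global bounds, Algebr. Comb. {\bf 3}
(2020), 839--854.

\bibitem{BDMS} E.~Basser, R.~Diethorn, R.~Miranda and M.~Stinson-Maas, Powers of
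edge ideals with linear quotients, arXiv:2412.03468.

\bibitem{Be} C.~Berge, Two theorems in graph theory, Proc. Nat. Acad. Sci. U.S.A.
{\bf 43} (1957), 842--844.

\bibitem{Bo} A.~Bouchet, Matchings and $\Delta$-matroids, Discrete Appl. Math.
{\bf 24} (1989), 55--62.

\bibitem{CH} A.~Conca and J.~Herzog, Castelnuovo--Mumford regularity of products
of ideals, Collect. Math. {\bf 54} (2003), 137--152.

\bibitem{CKV} A.~Constantinescu, T.~Kahle and M.~Varbaro, Linear syzygies,
hyperbolic Coxeter groups and regularity, Compos. Math. {\bf 155} (2019),
1076--1097.

\bibitem{DHS} H.~Dao, C.~Huneke and J.~Schweig, Bounds on the regularity and
projective dimension of ideals associated to graphs, J. Algebraic Combin.
{\bf 38} (2013), 37--55.

\bibitem{Di} G.~A.~Dirac, On rigid circuit graphs, Abh. Math. Sem. Univ. Hamburg
{\bf 25} (1961), 71--76.

\bibitem{Er} N.~Erey, Powers of edge ideals with linear resolutions,
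Comm. Algebra {\bf 46} (2018), 4007--4020.

\bibitem{EFHHKM} N.~Erey, S.~Faridi, H.~T.~H\`a, T.~Hibi, S.~Kara and A.~Macchia,
Gapfree graphs and powers of edge ideals with linear quotients, preprint, 2024.

\bibitem{Fr} R.~Fr\"oberg, On Stanley--Reisner rings, in: Topics in Algebra,
Banach Center Publ. {\bf 26}, Part 2 (1990), 57--70.

\bibitem{HH} J.~Herzog and T.~Hibi, {\sl Monomial Ideals}, Graduate Texts in
Mathematics {\bf 260}, Springer, 2011.

\bibitem{HHZ} J.~Herzog, T.~Hibi and X.~Zheng, Monomial ideals whose powers have
a linear resolution, Math. Scand. {\bf 95} (2004), 23--32.

\bibitem{HT} J.~Herzog and Y.~Takayama, Resolutions by mapping cones, Homology
Homotopy Appl. {\bf 4} (2002), 277--294.

\bibitem{HS} T.~Hibi and S.~A.~Seyed Fakhari, Linear quotients ordering of the
third power of the edge ideal of the pentagon, arXiv:2612.09401.

\bibitem{La} S.~Landsittel, Composite linear quotient orderings of ideals and
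modified anticycles, arXiv:2603.00752.

\bibitem{MV} N.~C.~Minh and T.~Vu, A characterization of graphs whose small
powers of their edge ideals have a linear free resolution, Combinatorica
{\bf 44} (2024), 337--353.

\bibitem{Ne} E.~Nevo, Regularity of edge ideals of $C_4$-free graphs via the
topology of the lcm-lattice, J. Combin. Theory Ser. A {\bf 118} (2011), 491--501.

\bibitem{NP} E.~Nevo and I.~Peeva, $C_4$-free edge ideals, J. Algebraic Combin.
{\bf 37} (2013), 243--248.

\bibitem{Ra} M.~S.~Ravi,Regularity of ideals and their radicals, Manuscripta Math. {\bf 68} (1990),
77--87.

\bibitem{JZ} A.~Soleyman Jahan and X.~Zheng, Pretty clean monomial ideals and
linear quotients, arXiv preprint, 2007; see also Ideals with linear quotients,
J. Combin. Theory Ser. A {\bf 117} (2010), 104--110.

\end{thebibliography}
\end{document}
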